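\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}

\begin{document}
\title{The threshold for Hamilton decompositions of regular oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $n$, every $d$-regular oriented graph on $n$ vertices with $d>n/3$ has a Hamilton decomposition. This is best possible, and for $d=n/3$ there are exactly three exceptions. The best previous bound, due to K\"uhn and Osthus, was $d\ge(3/8+o(1))n$. More generally, for $d\ge(1/4+o(1))n$ we characterize the graphs with no Hamilton decomposition and show that there are always $d-1$ edge-disjoint Hamilton cycles. The constant $1/4$ is also best possible. This answers a question of K\"uhn, Osthus and Treglown.
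\end{abstract}
\maketitle

\section{Introduction}

An \emph{oriented graph} is a digraph with no loops and at most one edge between any two vertices. It is \emph{$d$-regular} if all in- and outdegrees equal $d$. A \emph{Hamilton decomposition} is a partition of the edge set into directed Hamilton cycles. Regularity is necessary for such a decomposition, and Kelly conjectured in 1968 that for tournaments it is sufficient. K\"uhn, Osthus and Treglown~\cite{KOT} proved an approximate version: in a $d$-regular oriented graph on $n$ vertices with $d\ge(3/8+o(1))n$, almost all edges can be covered by edge-disjoint Hamilton cycles. K\"uhn and Osthus~\cite{KO} then obtained a full decomposition in the same range, and thus proved Kelly's conjecture for large $n$. This left the following question open.

\begin{question}[\cite{KOT}]\label{q}
Does some $c<3/8$ have the property that all large $cn$-regular oriented graphs on $n$ vertices have a Hamilton decomposition? Failing this, can almost all of their edges be covered by edge-disjoint Hamilton cycles?
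\end{question}

We determine the exact threshold for a decomposition. To describe the extremal graphs, take disjoint sets $V_1,V_2,V_3$ of size $d-1$ and three further vertices $z_1,z_2,z_3$, with indices modulo~$3$. Include all edges from $V_i\cup\{z_i\}$ to $V_{i+1}$. To obtain $D_1$, add all edges from $V_{i-1}$ to $z_i$ and the triangle $z_3z_2z_1$. To obtain $D_2$ and $D_3$, add instead all edges from $V_i$ to $z_i$, together with the triangle $z_1z_2z_3$ or $z_3z_2z_1$ respectively. These graphs are $d$-regular and have $3d$ vertices. Granet~\cite{Gr} observed that $D_1$ has no Hamilton decomposition.

\begin{thm}\label{third}
There is an $n_0$ such that a $d$-regular oriented graph $G$ on $n\ge n_0$ vertices with $d\ge n/3$ has a Hamilton decomposition if and only if $G$ is not isomorphic to $D_1$, $D_2$ or $D_3$. In particular, $G$ has a Hamilton decomposition whenever $d>n/3$.
\end{thm}

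We deduce this from a result which covers a much wider range. Call an oriented graph $G$ \emph{locked} if there are a directed triangle $Z$ in $G$ and two partitions $X_1,X_2,X_3$ and $Y_1,Y_2,Y_3$ of $V(G)$, with $|X_i|=|Y_i|$ for all $i$, such that
\begin{itemize}
\item every edge outside $Z$ goes from $X_i$ to $Y_i$ for some $i$, and
\item the three edges of $Z$ go from $X_1$ to $Y_2$, from $X_2$ to $Y_3$ and from $X_3$ to $Y_1$.
\end{itemize}
A $1$-factor has as many edges starting in $X_i$ as ending in $Y_i$, so it contains all of $Z$ or none of it. Hence a locked graph on more than three vertices has no Hamilton decomposition. The graphs $D_1,D_2,D_3$ are locked: take $X_i=V_i\cup\{z_i\}$, let $Y_i$ be $V_{i+1}\cup\{z_{i+1}\}$ for $D_1$ and $V_{i+1}\cup\{z_i\}$ for the other two, and relabel if necessary. Our main result says that there is no other obstruction.

\begin{thm}\label{main}
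For every $\alpha>0$ there is an $n_0$ such that the following holds for every $d$-regular oriented graph $G$ on $n\ge n_0$ vertices with $d\ge(1/4+\alpha)n$.
\begin{itemize}
\item[(i)] $G$ has a Hamilton decomposition if and only if it is not locked.
\item[(ii)] $G$ contains $d-1$ edge-disjoint Hamilton cycles.
\end{itemize}
\end{thm}

Deleting $1$-factors which avoid $Z$ from $D_1$ gives locked graphs of every smaller positive degree. So the first part of Question~\ref{q} holds precisely for $c>1/3$. The second part holds for all $c>1/4$, with at most $n$ edges left uncovered. The constant $1/4$ cannot be lowered, as the disjoint union of two regular tournaments shows.

The bound $3n/8$ in the earlier results arises because denser oriented graphs are robust outexpanders, and the theorem of~\cite{KO} applies to these. At about $3n/8$, H\"aggkvist~\cite{Hag} found almost regular oriented graphs with no Hamilton cycle. For regular oriented graphs, Jackson~\cite{Ja} conjectured that $n\le 4d+1$ guarantees one Hamilton cycle if $d>2$. Lo, Patel and Y{\i}ld{\i}z proved this for large $n$, first approximately~\cite{LPY1} and then exactly~\cite{LPY2}.

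Decompositions below $3n/8$ have been studied for multipartite tournaments. Granet~\cite{Gr} showed that large regular bipartite tournaments have a Hamilton decomposition. K\"uhn and Osthus~\cite{KO2} had conjectured the same for regular tripartite tournaments, which have $d=n/3$, but $D_1$ is a counterexample. Di Braccio, Lada, Patel, Pehova and Skokan~\cite{DLPPS} proved that regular tripartite tournaments contain $(1-o(1))d$ edge-disjoint Hamilton cycles. Since $D_1,D_2,D_3$ are all tripartite tournaments, Theorem~\ref{third} shows that for large $n$ they are the only counterexamples to that conjecture.

Section~\ref{sketch} outlines the argument, and Sections~\ref{tools} and~\ref{useful} contain the tools we need. We prove Theorem~\ref{main} in Section~\ref{proof}. In Section~\ref{last} we deduce Theorem~\ref{third} and state what remains open.

\section{Sketch of the proof of Theorem~\ref{main}}\label{sketch}

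Regard $G$ as a bipartite graph between tails and heads. This graph splits into at most three well-connected parts, with few \emph{cross} edges between them. Every Hamilton cycle has to use the cross edges in a balanced way. This viewpoint, and the use of flows to find a balanced path system, come from Lo, Patel and Y{\i}ld{\i}z~\cite{LPY1,LPY2}, who build on the robust components of~\cite{KLOS}.

The first half of the proof distributes \emph{all} cross edges, and all edges at a few exceptional vertices, among $d$ balanced linear forests. Systems of this kind are also central in~\cite{CKLOT,Gr}. Balance alone is a flow condition, and the difficulty is to avoid short cycles. We divide the edges into groups, each meant for a bounded number of forests, so that the dangerous cycles within a group are disjoint. Breaking these cycles then becomes a problem about signed sums of vectors, in which a locked triangle is the only obstruction.

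The second half extends the forests to a Hamilton decomposition. We would like to apply the theorem of~\cite{KO} inside each part. However, the rest of a Hamilton cycle determines how the heads of a part are joined to its tails, and this changes from one cycle to the next. So we cut the parts into small \emph{pieces}. For each piece we construct in advance many path systems which cover everything else and which all join its heads to its tails \emph{in the same way}. We then use up all edges outside the pieces, first approximately (as in~\cite{KOT,FLS,GGKLO}) and then exactly. What remains in each piece is a regular expander, and the theorem of~\cite{KO} applies to it. The general strategy of forcing the leftover into a prescribed structure goes back to~\cite{KKO,KO}.

\section{Notation and robust expansion}\label{tools}

\subsection{Notation}
The edge $xy$ has \emph{tail} $x$ and \emph{head} $y$. Paths and cycles in digraphs are directed, and a \emph{linear forest} is a union of vertex-disjoint paths. We identify a subgraph $L$ with its edge set and write $V(L)$ for the set of ends of its edges. A vertex of the host graph is a \emph{free tail} of $L$ if it has no outedge in $L$, and a \emph{free head} if it has no inedge in $L$.

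For $X,Y\subseteq V(G)$, not necessarily disjoint, $G[X,Y]$ is the undirected bipartite graph whose classes are disjoint copies of $X$ and $Y$ and whose edges are the edges of $G$ from $X$ to $Y$. We put $\hat G:=G[V(G),V(G)]$. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Constants implicit in $O(\cdot)$ are absolute, and rounding is ignored where it is immaterial.

\subsection{Concentration}
We use Azuma's inequality and the bounded differences inequality, for independent variables and for random permutations (see~\cite{McD}). We shall sample edges or vertices of a graph on $O(n)$ vertices at constant rates. With probability $1-e^{-n^{\Omega(1)}}$, every degree is then within $o(n)$ of its expectation. Similarly, the number of surviving walks of a fixed length $t$ between given ends $x,y$ is within $o(n^{t-1})$ of its expectation. Indeed, a vertex is internal to at most $tn^{t-2}$ such walks, an edge at $x$ or $y$ lies on at most $tn^{t-2}$, and any other edge lies on at most $tn^{t-3}$.

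\subsection{Known results}
A digraph on $m$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if for every vertex set $S$ with $\tau m\le|S|\le(1-\tau)m$, at least $|S|+\nu m$ vertices have at least $\nu m$ inneighbours in $S$. Part (i) of the next theorem is from~\cite{KOT2} and part (ii) is from~\cite{KO}.

\begin{thm}\label{expander}
Let $1/m\ll\nu\le\tau\ll\delta<1$. Let $D$ be a robust $(\nu,\tau)$-outexpander on $m$ vertices with all in- and outdegrees at least $\delta m$. Then {\rm(i)} $D$ has a Hamilton cycle, and {\rm(ii)} if $D$ is regular, it has a Hamilton decomposition.
\end{thm}

We also need Alon's bound on directed linear arboricity~\cite[Section~5.5]{AS}. It is stated there for regular digraphs, but a digraph with all in- and outdegrees at most $\Delta$ is contained in a $\Delta$-regular one.

\begin{thm}\label{alon}
The edges of a digraph with all in- and outdegrees at most $\Delta$ can be partitioned into $\Delta+o(\Delta)$ linear forests.
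\end{thm}

\section{Useful results}\label{useful}

\subsection{Mixing graphs}
The following form of expansion passes easily to random subgraphs. Fix an odd integer $t\ge3$. A bipartite graph with classes $X,Y$ of the same size $m$ is \emph{$(\eps,\nu)$-mixing} if any two of its degrees differ by at most $\eps m$, and every $x\in X$ is joined to every $y\in Y$ by at least $\nu m^{t-1}$ walks of length $t$. Note that all degrees are then at least $\nu m$.

\begin{prop}\label{stable}
Let $H$ be $(\eps,\nu)$-mixing with classes of size $m$, and let $\xi\le\nu/(4t)$. Delete equally many vertices, at most $\xi m$, from both classes, and delete at most $\xi m$ further edges at each vertex. The resulting graph is $(2\eps+4\xi,\nu/2)$-mixing.
\end{prop}
\begin{proof}
Each degree drops by at most $2\xi m$, and each number of walks by at most $2t\xi m^{t-1}$.
\end{proof}

Given a bijection $\mu:Y\to X$, let $H_\mu$ be the digraph on $X$ with the edges $x\mu(y)$ for $xy\in E(H)$, loops being deleted. A Hamilton cycle of $H_\mu$ corresponds to a perfect matching of $H$.

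\begin{lemma}\label{contract}
Let $1/m\ll\eps\ll\nu,1/t$. Let $H$ be $(\eps,\nu)$-mixing with classes $X,Y$ of size $m$, and let $\mu:Y\to X$ be a bijection. Then $H_\mu$ has a Hamilton cycle. If $H$ is regular and no $y\in Y$ is adjacent to $\mu(y)$, then $H_\mu$ has a Hamilton decomposition.
\end{lemma}
\begin{proof}
Choose $\eps\ll\nu'\ll\tau\ll\nu,1/t$. By Theorem~\ref{expander} it suffices to show that $H_\mu$ is a robust $(\nu',\tau)$-outexpander. Let $S\subseteq X$ with $\tau m\le|S|\le(1-\tau)m$, and let $T$ be the set of vertices in $Y$ with at least $2\nu'm$ neighbours in $S$. Suppose that $|T|<|S|+\nu'm$. We have $e(S,Y\setminus T)\le2\nu'm^2$, and comparing the degree sums of $S$ and $T$ gives $e(X\setminus S,T)\le(\eps+3\nu')m^2$. So at most $6\nu'm^2$ edges leave $S\cup T$. Every walk from $S$ to $Y\setminus T$ uses one of them, so there are at most $6t\nu'm^{t+1}$ such walks of length $t$. But there are at least $|S||Y\setminus T|\nu m^{t-1}\ge\tau^2\nu m^{t+1}/2$, a contradiction.
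\end{proof}

\subsection{Extending linear forests}
The next lemma is a variant of an argument in~\cite{LPY2}.

\begin{lemma}\label{complete}
Let $1/m\ll\eps\ll\nu,1/t$. Let $G$ be a digraph and let $L$ be a linear forest on $V(G)$, whose edges need not lie in $G$. Partition the free tails of $L$ into $X_1^*,\dots,X_\ell^*$ and the free heads into $Y_1^*,\dots,Y_\ell^*$, where $|X_a^*|=|Y_a^*|\ge m$. Suppose that
\begin{itemize}
\item each $G[X_a^*,Y_a^*]$ has an $(\eps,\nu)$-mixing spanning subgraph $H_a$, and
\item the graph on $[\ell]$ in which $ab$ is an edge whenever $X_a^*\cap Y_b^*\ne\emptyset$ is connected.
\end{itemize}
Then $L$ extends to a Hamilton cycle by edges of $H_1\cup\dots\cup H_\ell$.
\end{lemma}
\begin{proof}
Extend $L$ to a permutation of $V(G)$ by arbitrary bijections $X_a^*\to Y_a^*$. For each $a$ in turn, remove the $a$th bijection. The cycles meeting $X_a^*$ break into paths from $Y_a^*$ to $X_a^*$, which define a bijection $\mu:Y_a^*\to X_a^*$. By Lemma~\ref{contract}, some perfect matching of $H_a$ joins these paths into one cycle, and we insert it. Each step only coarsens the partition of $V(G)$ into cycles. So in the end each $X_a^*\cup Y_a^*$ lies on a single cycle. These cycles coincide by the connectivity assumption, and there are no others as $L$ is acyclic.
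\end{proof}

\subsection{Signed sums of vectors}
Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the unit vectors of $\mathbb Z^3$. Call a vector \emph{short} if it equals $\mathbf e_i-\mathbf e_j$ for some $i,j$, possibly equal. The six nonzero short vectors form a regular hexagon.

\begin{lemma}\label{signs}
Let $u_1,\dots,u_N$ be short vectors whose sum has even coordinates. Let $\mathcal Z$ be a family of disjoint subsets of $[N]$, each of size at least $3$. Then one of the following holds.
\begin{itemize}
\item[(a)] There are signs $\chi_j\in\{-1,1\}$ with $\sum\chi_ju_j=0$ which are not constant on any member of $\mathcal Z$.
\item[(b)] The set $\{j:u_j\neq0\}$ is a member of $\mathcal Z$ of size $3$.
\end{itemize}
\end{lemma}
\begin{proof}
The difference of two short vectors is short unless both are nonzero and their angle is at least $120^\circ$. So each member of $\mathcal Z$ either contains two vectors with short difference, or consists of three nonzero vectors with sum zero. In the latter case call it \emph{tight}. In each other member choose two vectors with short difference, one of them zero if possible. Require these two to get opposite signs, and replace them by their difference.

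Call the resulting vectors outside the tight triples \emph{loose}. Their sum has even coordinates. Viewing the nonzero ones as edges of a multigraph on $[3]$ and taking an Eulerian orientation, we can sign them so that they sum to zero. With nonconstant signs, a tight triple can be made to contribute $2u$ for any nonzero short $u$. So two tight triples can cancel, and so can three. Thus (a) holds unless there is exactly one tight triple.

In that case, if some loose vector is nonzero, we reverse its sign and compensate with the tight triple, which again gives (a). So suppose all loose vectors are zero. Each member of $\mathcal Z$ which is not tight has a third vector outside its chosen pair, and this vector is zero. Hence its chosen pair contains a zero vector, and so consists of two zero vectors. This gives (b).
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

Our main task is to show that if $G$ is not locked then it has a Hamilton decomposition. Part (ii) is deduced at the end of the section. Write $V:=V(G)$ and note that $n/4<d<n/2$.

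\subsection{Partitioning the vertex set}
Choose $1/n\ll\rho_1\ll\rho_2\ll\rho_3\ll\rho_4\ll\alpha$. For $k\le4$, a \emph{$k$-split} is a partition of $V(\hat G)$ into $k$ parts of size at least $n/4$, with at most $\rho_kn^2$ edges between different parts. Suppose that a part meets the two classes of $\hat G$ in $X$ and $Y$. Regularity gives $\big||X|-|Y|\big|\le4\rho_kn$, so $|X|,|Y|\ge n/10$. Averaging the degrees now gives $|X|,|Y|\ge d-10\rho_kn\ge(1/4+\alpha/2)n$. In particular there is no $4$-split.

Let $k\le3$ be largest such that a $k$-split exists, and take one with as few edges between the parts as possible. It gives partitions $X_1,\dots,X_k$ and $Y_1,\dots,Y_k$ of $V$. A \emph{cross edge} is an edge from $X_i$ to $Y_j$ with $i\ne j$. Since the $\rho_j$ are far apart, we can choose constants with
\[
\rho_k\ll\eps\ll\beta\ll\gamma_1\ll\gamma_2\ll\gamma_3\ll1/K\ll\theta\ll1/t\ll\rho_{k+1},
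\]
where $K$ is an integer and $t$ is an odd integer. Put $\nu:=4^{-t-1}$, $q:=\lfloor\gamma_2n\rfloor$ and $r:=\lfloor\gamma_3n\rfloor$.

Let $W_0$ be the set of vertices incident with at least $\sqrt{\rho_k}n$ cross edges, so $|W_0|\le2\sqrt{\rho_k}n$. Form a multidigraph on $[k]$ with one arc $ij$ for every vertex of $(X_i\cap Y_j)\setminus W_0$. Its in- and outdegrees differ by $O(\sqrt{\rho_k}n)$ at each node, so deleting $O(\sqrt{\rho_k}n)$ paths makes them equal. Add the vertices corresponding to the deleted arcs to $W_0$, and call the resulting set $W$.

The vertices of $U:=V\setminus W$ are \emph{ordinary}. Put $X_i':=X_i\cap U$ and $Y_i':=Y_i\cap U$. An edge is \emph{special} if it is a cross edge or meets $W$, and $E^*$ denotes the set of special edges. We claim the following.
\begin{itemize}
\item[(P1)] $|W|\le\eps n$, $|E^*|\le\eps n^2$ and $|X_i'|=|Y_i'|\ge n/4$. Each ordinary vertex is incident with at most $\eps n$ special edges.
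\item[(P2)] Each vertex of $X_i$ has at least $d/3$ outneighbours in $Y_i$, and each vertex of $Y_i$ has at least $d/3$ inneighbours in $X_i$.
\item[(P3)] Each $G[X_i',Y_i']$ is $(4\eps,\nu)$-mixing.
\item[(P4)] The graph on $[k]$ in which $ij$ is an edge whenever $|X_i'\cap Y_j'|\ge\alpha n/4$ is connected.
\end{itemize}
Property (P1) holds by construction. If (P2) failed, moving one vertex of $\hat G$ would give a better $k$-split.

For (P3), let $H:=G[X_i',Y_i']$. Its degrees lie between $d-\eps n\ge n/4$ and $d$. Consider a cut $(S,\bar S)$ of $H$ with $|S|\le|\bar S|$. If $|S|\le n/4$, then $e(S,\bar S)\ge|S|n/4-|S|^2/2\ge|S|n/8$. Otherwise $e(S,\bar S)\ge\rho_{k+1}n^2/2$, since there is no $(k+1)$-split. So $H$ has conductance at least $\rho_{k+1}$. Let $N$ be its normalized adjacency matrix, whose nonzero entries are $(d_H(x)d_H(y))^{-1/2}$. By Cheeger's inequality (see~\cite{Ch}) and the symmetry of a bipartite spectrum, all eigenvalues of $N$ other than the simple eigenvalues $\pm1$ have modulus at most $\lambda:=1-\rho_{k+1}^2/2$. Each column of $N$ has squared norm at most $4/n$. So for $x,y$ in different classes,
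\[
(N^t)_{xy}\ge\frac{\sqrt{d_H(x)d_H(y)}}{e(H)}-\frac{4\lambda^{t-2}}n\ge\frac1{4n}.
\]
Each walk contributes at most $(4/n)^t$ to this entry, and (P3) follows.

For (P4), let $I$ be a nonempty proper subset of $[k]$. Passing to the complement if necessary, we may assume that $S:=\bigcup_{i\in I}X_i'$ has size at most $n/2$. As $G$ is oriented, some vertex of $S$, say in $X_i'$, has at most $n/4$ outneighbours in $S$, and so at least $\alpha n$ outside $S$. All but $\eps n$ of these lie in $Y_i'$. Hence $|X_j'\cap Y_i'|\ge\alpha n/4$ for some $j\notin I$.

\subsection{Choosing the pieces}
For $w\in W$ and $j\in[k]$, the edges from $w$ to $Y_j'$ form an \emph{outbundle} of $w$, and the edges from $X_j'$ to $w$ form an \emph{inbundle}. A bundle is \emph{heavy} if it has at least $\theta n$ edges. Edges in heavy bundles are \emph{flexible}, and all other special edges are \emph{rigid}. Exactly one outbundle and one inbundle of $w$ consist of non-cross edges. We call these its \emph{home bundles}, and their edges \emph{home edges}. By (P2) they have size at least $d/3-\eps n$, so they are heavy. It follows that a rigid edge with an ordinary end is a cross edge, and that every vertex is incident with at most $5\theta n$ rigid edges. For $i\ne j$ let $E_{ij}$ be the set of rigid edges from $X_i$ to $Y_j$. Call $E_{ij}$ \emph{large} if $|E_{ij}|\ge d/10$.

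Independently and at random, split each $X_i'$ and each $Y_i'$ into $K$ sets whose sizes are as equal as possible. Pair them up into \emph{pieces} $(S_p,T_p)$ with $S_p\subseteq X_i'$, $T_p\subseteq Y_i'$ and $|S_p|=|T_p|$. We say that such a piece \emph{belongs to part $i$}. There are $kK$ pieces, and we put $U_p:=S_p\cup T_p$. Choose also a random linear order of $V$. With positive probability the following hold.
\begin{itemize}
\item[(P5)] If $p$ belongs to part $i$, then each vertex of $X_i'$ has $(d\pm2\eps n)/K$ outneighbours in $T_p$, and each vertex of $Y_i'$ has $(d\pm2\eps n)/K$ inneighbours in $S_p$. Moreover, $G[S_p,T_p]$ is $(O(\eps),\nu/2)$-mixing.
\item[(P6)] $T_p\not\subseteq S_p$ for all $p$. The graph on the pieces in which $pp'$ is an edge whenever $|S_p\cap T_{p'}|\ge\alpha n/(5K^2)$ is connected.
\item[(P7)] For each large $E_{ij}$ and each $p$, at least $|E_{ij}|/5$ edges of $E_{ij}$ go forwards in the order and avoid $U_p$.
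\end{itemize}
Indeed, (P5) and (P6) follow from (P1), (P3) and (P4) by concentration. For (P7) we use Chebyshev's inequality. The number of forward edges in $E_{ij}$ has mean $|E_{ij}|/2$ and variance $O(\theta n|E_{ij}|)$, so it is below $2|E_{ij}|/5$ with probability $O(\theta)$. The sum of the $E_{ij}$-degrees over $S_p$ has mean $O(|E_{ij}|/K)$ and variance $O(\eps n|E_{ij}|)$, so it exceeds $|E_{ij}|/10$ with probability $O(\eps)$. The same holds for $T_p$, and a union bound gives (P7).

\subsection{Balanced systems of special edges}
For an edge $e$ from $X_i$ to $Y_j$ put $\phi(e):=\mathbf e_i-\mathbf e_j$, and let $\mathbf b:=\sum_i(|X_i|-|Y_i|)\mathbf e_i$. For a positive integer $\ell$, a \emph{fractional $\ell$-system} is a weighting $x:E^*\to[0,1]$ such that
\begin{itemize}
\item for each $w\in W$, its outedges have total weight $\ell$ and its inedges have total weight $\ell$, and
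\item $\sum_e x(e)\phi(e)=\ell\mathbf b$.
\end{itemize}
An \emph{$\ell$-system} is a subset of $E^*$ whose indicator function has these properties. Since $G$ is $d$-regular, $E^*$ is a $d$-system. Let $A_i$ be the set of special edges with tail in $X_i'$, and let $B_i$ be the set of those with head in $Y_i'$. As $|X_i'|=|Y_i'|$, the second condition is equivalent, given the first, to
\begin{equation}\label{bal}
x(A_i)=x(B_i)\qquad\text{for all }i\in[k].
\end{equation}

Let $\mathcal A$ be the family consisting of the following sets:
\begin{itemize}
\item for each $w\in W$, the set of its outedges, and its home outbundle;
\item for each $i$, the set $A_i$, and the set of cross edges in $A_i$;
\item for each $v\in V$, the set of its rigid outedges.
\end{itemize}
Define $\mathcal B$ analogously, using inedges and the $B_i$. Within each family, any two sets are disjoint or nested. We use the standard rounding argument behind Baranyai's theorem~\cite{Ba}.

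\begin{lemma}\label{round}
\begin{itemize}
\item[(i)] For every fractional $\ell$-system $x$ there is a random $\ell$-system $L$ such that $\mathbb P(e\in L)=x(e)$ for all $e$, and $\lfloor x(S)\rfloor\le|L\cap S|\le\lceil x(S)\rceil$ for all $S\in\mathcal A\cup\mathcal B$.
\item[(ii)] Every $a\ell$-system $H$ can be partitioned into $a$ $\ell$-systems, each containing $\lfloor|H\cap S|/a\rfloor$ or $\lceil|H\cap S|/a\rceil$ edges of every $S\in\mathcal A\cup\mathcal B$.
\end{itemize}
\end{lemma}
\begin{proof}
Form a network with a node for each member of $\mathcal A$ and for each member of $\mathcal B$. Each non-maximal $S\in\mathcal A$ receives flow $x(S)$ from its parent, and each non-maximal $S\in\mathcal B$ sends flow $x(S)$ to its parent. Each $e\in E^*$ gives an arc with flow $x(e)$, from the least member of $\mathcal A$ containing $e$ to the least member of $\mathcal B$ containing $e$. Finally, send flow $x(A_i)$ from $B_i$ to $A_i$, and flow $\ell$ from the set of inedges of each $w\in W$ to the set of its outedges.

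By~\eqref{bal} this is a circulation. Circulation polytopes with integer bounds are integral, so it is a convex combination of circulations in which every value is rounded up or down. This proves (i). For (ii), apply (i) with weight $1/a$ on $H$, remove the resulting $\ell$-system and use induction on $a$.
\end{proof}

\subsection{Breaking the cycles in a group}
From now on let $s:=2400$. A \emph{rigid cycle} is a cycle of rigid edges.

\begin{lemma}\label{group}
Let $H$ be an $s$-system with at least four cross edges. Suppose that in $H$ every vertex has at most one rigid outedge and at most one rigid inedge, and every $w\in W$ has a home outedge and a home inedge. Then $H$ can be partitioned into $s$ $1$-systems, none of which contains a rigid cycle.
\end{lemma}
\begin{proof}
The rigid cycles of $H$ are vertex-disjoint and have length at least $3$. A \emph{colouring} is a partition of $H$ into $1$-systems $L_1,\dots,L_s$. Colourings exist by Lemma~\ref{round}(ii).

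Given two colours $a,b$, link two edges of $L_a\cup L_b$ if they have the same tail in $W$ or the same head in $W$. The components of this relation are the \emph{$ab$-chains}. A flexible edge has only one end in $W$, and no two rigid edges are linked. So a chain is either a pair of flexible edges, or one rigid edge together with one flexible edge at each of its ends in $W$.

Distinguish one edge in each chain, namely the rigid edge if there is one. The \emph{vector} of the chain is $\sum\pm\phi(e)$, with a plus sign for the distinguished edge and a minus sign for the others. The contributions of the ends in $W$ cancel, so this vector is short. The vectors of all $ab$-chains sum to $2\mathbf b$ modulo $2$.

To \emph{flip} a chain is to exchange the two colours on it. After any set of flips, give a chain the sign $+1$ if its distinguished edge has colour $a$, and $-1$ otherwise. We have a colouring again precisely when the signed sum of the vectors is zero. In particular, a chain with vector zero can always be flipped, and this recolours at most one rigid edge.

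Suppose that the lemma fails. Take a colouring with as few monochromatic rigid cycles as possible, labelled so that $L_1$ contains a rigid cycle $Z$. Subject to this, let $L_1$ have as few rigid edges as possible. For each $b\ne1$ apply Lemma~\ref{signs} to the $1b$-chains, with one member of $\mathcal Z$ for each rigid cycle in $L_1\cup L_b$. Outcome (a) contradicts minimality, so (b) holds. The triangle in (b) must be $Z$, since otherwise one flip breaks $Z$. Thus $Z$ is a triangle, and
\begin{equation}\label{zero}
\text{for all $b\neq1$, every $1b$-chain containing no edge of $Z$ has vector zero.}
\end{equation}
If $L_1$ had a rigid edge outside $Z$, we could move it to any colour $b$ by a flip. This creates a monochromatic rigid cycle for at most one $b$, contradicting the choice of $L_1$. So $L_1$ has no rigid edges outside $Z$.

Let $w\in W\setminus V(Z)$. Its outedge in $L_1$ is flexible and forms a chain with each other flexible outedge of $w$ in $H$. By~\eqref{zero} these edges all lie in one bundle, which must be the home bundle. The same holds for inedges. Applying~\eqref{zero} once more, we see that $\phi(e)=0$ for each rigid $e\in H$ disjoint from $V(Z)$. So in \emph{any} colouring, all chains through the edges of a rigid cycle other than $Z$ have vector zero, and such cycles can be broken one at a time. To reach a contradiction, it therefore suffices to find a colouring in which $Z$ is not monochromatic.

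Give every edge of $H$ weight $1/s$, and let $\lambda>0$ be tiny. If some $e\in Z$ has $\phi(e)=0$, add $\lambda$ to its weight. Otherwise there are distinct cross edges $e\in Z$ and $f\in H$ with $\phi(f)=\pm\phi(e)$, because $H$ has at least four cross edges and there are only three nonzero short vectors up to sign. In this case add $\lambda$ to the weight of $e$ and $\mp\lambda$ to that of $f$. In both cases, restore the total weights at $W$ by adjusting home edges of $H$.

We obtain a fractional $1$-system which is supported on $H$ and is not constant on $Z$. By Lemma~\ref{round}(i), some $1$-system $L\subseteq H$ contains some but not all edges of $Z$. Partitioning $H\setminus L$ by Lemma~\ref{round}(ii) gives the required colouring.
\end{proof}

\subsection{Distributing the special edges}

\begin{lemma}\label{forests}
Suppose that $G$ is not locked. Then $E^*$ can be partitioned into $1$-systems $L_1,\dots,L_d$ such that
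\begin{itemize}
\item[(i)] each $L_c$ is a linear forest with $O(\eps n)$ edges, and
\item[(ii)] there are disjoint sets $I_p\subseteq[d]$ of size $r$, one for each piece $p$, such that $L_c$ avoids $U_p$ for all $c\in I_p$.
\end{itemize}
\end{lemma}
\begin{proof}
We refer to the indices $c$ as \emph{colours}. It suffices to find a partition into $1$-systems of size $O(\eps n)$ whose \emph{rigid} edges satisfy (i) and (ii). To see this, uncolour all flexible edges and treat the heavy bundles one at a time. A bundle with $b\ge\theta n$ edges has to be matched to the $b$ colours which used it. Say that an edge with ordinary end $v$ \emph{suits} the colour $c$ unless $v$ already lies on an edge of colour $c$, or $c\in I_p$ and $v\in U_p$ for some $p$. Each edge fails to suit at most $\eps n+2r<b/2$ colours. Each colour is unsuited to $O(\eps n+n/K)<b/2$ edges. So Hall's theorem gives a suitable matching. Each colour class is then again a $1$-system, and it is a linear forest since every added edge brings in a new vertex.

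\medskip\noindent{\bf Case 1.} \emph{Either $\mathbf b\ne0$, or at least $d/100$ cross edges have an ordinary end.}

\smallskip
We first remove, one at a time, $r$ $1$-systems for each piece $p$. We then remove fewer than $s$ further ones, for an arbitrary piece, so that the number of remaining colours is divisible by $s$. This makes at most $4Kr$ in all. Each will have $O(\eps n)$ edges, and its rigid edges will form a linear forest avoiding $U_p$. If $\mathbf b=0$ we simply use home edges only.

If $\mathbf b\ne0$, we also require each of these $1$-systems to contain at most $10|E_{ij}|/d$ edges of each $E_{ij}$. In particular it contains none if $E_{ij}$ is not large. To find the next one, weight the unused special edges as follows.
\begin{itemize}
\item If $E_{ij}$ is large, spread weight $|E_{ij}|/d$ evenly over its unused forward edges avoiding $U_p$. By (P7) there are at least $(1/5-40Kr/d)|E_{ij}|\ge|E_{ij}|/10$ of these.
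\item If $E_{ij}$ is not large, give each of its edges weight $1/d$.
\item For each heavy bundle which is not a home bundle and originally had $b$ edges, spread weight $b/d$ evenly over its unused edges. At least $b/2$ of them are unused.
\end{itemize}
The rigid edges at any vertex have total weight at most $50\theta n/d\le1/3$. By (P2), the flexible outedges of any $w\in W$ have total weight at most $2/3$, and so do its flexible inedges. So we can bring these totals up to $1$ using unused home edges. All other edges get weight $0$. The total weight on the edges from $X_i$ to $Y_j$, for $i\neq j$, is the same as if every edge had weight $1/d$. Hence we have a fractional $1$-system, and its total weight is $O(\eps n)$.

Apply Lemma~\ref{round}(i). There are at most six sets $E_{ij}$, so by Markov's inequality some outcome $L$ satisfies $|L\cap E_{ij}|\le10|E_{ij}|/d$ for all of them. This $L$ has $O(\eps n)$ edges. Its rigid edges all go forwards and avoid $U_p$, and each vertex has at most one rigid outedge and one rigid inedge. So $L$ is as required.

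The remaining special edges form an $as$-system with $d-4Kr\le as\le d$. Use Lemma~\ref{round}(ii) to partition it into $a$ $s$-systems, called \emph{groups}. Each group has $O(\eps n)$ edges. Since $5\theta n\le a$ and each home bundle still has at least $a$ edges, every group satisfies the degree conditions of Lemma~\ref{group}.

If $\mathbf b\ne0$, then every group has at least $s$ cross edges. If $\mathbf b=0$, then no cross edge has been removed, and one of the at most six sets $A_i,B_i$ contains at least $d/600$ cross edges. So every group has at least $s/600=4$ of them. Applying Lemma~\ref{group} to each group completes Case~1.

\medskip\noindent{\bf Case 2.} \emph{$\mathbf b=0$, and fewer than $d/100$ cross edges have an ordinary end.}

\smallskip
Let $F$ consist of the cross edges and the edges inside $W$. Thus $E^*\setminus F$ is the set of home edges. View an edge of $F$ from $X_i$ to $Y_j$ as an arc $ij$ on $[k]$. Since $\mathbf b=0$, these arcs can be partitioned into cycles, loops included. Call the corresponding subsets of $F$ \emph{atoms}. An atom has at most three edges, with distinct tails and distinct heads. So it is either a linear forest or a directed triangle of $G$. Choose the partition with as few triangles as possible.

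Suppose that some atom $Z=\{e_1,e_2,e_3\}$ is a triangle, say with arcs $12,23,31$. As $G$ is not locked, there is another atom $A$ consisting of cross edges. Note that replacing one edge of a triangle by a different edge never gives a triangle.
\begin{itemize}
\item If $|A|=2$, exchange an edge of $A$ with the edge of $Z$ having the same arc.
\item If $A$ has arcs $21,32,13$, replace $A$ and $Z$ by three atoms of size $2$.
\item Otherwise $A=\{f_1,f_2,f_3\}$, where $f_j$ has the same arc as $e_j$. Exchange $e_j$ and $f_j$ for some $j$ such that $A-f_j+e_j$ is not a triangle. If there were no such $j$, any two edges of $A$ would form a path. Then $A$ would be a triangle and $f_1=e_1$, which is false.
\end{itemize}
In each case the number of triangles drops. So all atoms are linear forests.

Choose the sets $I_p$ arbitrarily. Each vertex is incident with at most $d/100+|W|\le d/50$ edges of $F$, so each atom meets at most $6d/50$ others. Hence we can greedily give the atoms colours outside $\bigcup I_p$, so that atoms of the same colour are vertex-disjoint and at most one of them has an ordinary vertex. For each $w\in W$, distribute its home outedges among the colours in which it has no outedge, one to each, and do the same for its inedges. This gives the required $1$-systems.
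\end{proof}

\subsection{Reserving path systems for the pieces}
Assume that $G$ is not locked, and fix $L_c$ and $I_p$ as in Lemma~\ref{forests}. By (P1), each ordinary vertex lies on at most $\eps n$ of the $L_c$. Let $I:=\bigcup I_p$. Choose a set $J$ of $q$ further colours, and let $M$ be the set of the remaining $d-kKr-q$ colours. Let $G_0$ be the graph of non-special edges. We shall repeatedly use the following consequence of~\eqref{bal}.
\begin{itemize}
\item[($*$)] If a linear forest consists of $L_c$ and further edges, each going from some $X_i'$ to $Y_i'$, then its free tails and free heads are ordinary, and for every $i$ it has as many free tails in $X_i'$ as free heads in $Y_i'$.
\end{itemize}

For each piece $p$, fix a bijection $\mu_p:T_p\to S_p$ which is the identity on $S_p\cap T_p$. Form $R_p$ by keeping each edge of $G[S_p,T_p]$, other than those of the form $\mu_p(y)y$, independently with probability $K(r+q-\gamma_1n)/d$. This probability lies in $[\gamma_3,1]$. By (P5) we may assume that
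\begin{equation}\label{Rp}
R_p\text{ is }(O(\eps),\nu\gamma_3^t/4)\text{-mixing, with all degrees }r+q-\gamma_1n\pm O(\eps n).
\end{equation}
Let $R:=\bigcup R_p$.

\begin{lemma}\label{paths}
There are edge-disjoint linear forests $P_c$ for $c\in I$, with $L_c\subseteq P_c\subseteq L_c\cup(G_0\setminus R)$, such that the following holds. If $c\in I_p$, then $P_c$ consists of one path from $y$ to $\mu_p(y)$ for each $y\in T_p$, and these paths partition $V$. (The path is trivial if $y\in S_p$.)
\end{lemma}
\begin{proof}
We construct the $P_c$ in turn. Let $c\in I_p$, and let $G'$ be obtained from $G_0$ by deleting $R$ and the forests already constructed. Each vertex has lost $O(Kr)$ edges. Write $T_p=\{y_1,\dots,y_m\}$ with $y_1\notin S_p$, which is possible by (P6).

An oriented graph on at most $n$ vertices with all in- and outdegrees at least $(1/4+\alpha/2)n$ has diameter at most $3/\alpha$. Indeed, every nonempty set of at most $n/2$ vertices contains a vertex with at least $\alpha n/2$ outneighbours outside the set, and similarly for inneighbours. So the out-balls and in-balls around any two vertices exceed size $n/2$ within $1/\alpha+1$ steps, and then they meet.

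This degree condition holds in $G'$ even after deleting $O(n/(\alpha K))$ vertices. So we can greedily choose vertex-disjoint paths $Q_2,\dots,Q_m$ in $G'$ of length at most $3/\alpha$, where $Q_j$ goes from $y_j$ to $\mu_p(y_j)$ and has no internal vertex in $U_p\cup V(L_c)$. Add the auxiliary edges $\mu_p(y_j)y_{j+1}$ for $1\le j\le m$, where $y_{m+1}:=y_1$. This gives a single path $Q$ from $\mu_p(y_1)$ to $y_1$, which is vertex-disjoint from $L_c$.

The linear forest $L_c\cup Q$ satisfies ($*$) and has $O(n/(\alpha K))$ vertices. By (P3), (P4) and Proposition~\ref{stable}, Lemma~\ref{complete} extends it to a Hamilton cycle using edges of $G'$. Deleting the auxiliary edges leaves $Q_2,\dots,Q_m$ and a path from $y_1$ to $\mu_p(y_1)$. These form $P_c$.
\end{proof}

Note that for $c\in I_p$, the set of free tails of $P_c$ is $S_p$ and the set of free heads is $T_p$.

\subsection{Covering almost all the remaining edges}
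Let $G_1$ be obtained from $G_0$ by deleting $R$ and all the $P_c$. By~\eqref{Rp}, every ordinary vertex has in- and outdegree
\[
d-(r+q-\gamma_1n)-(kK-1)r\pm O(\eps n)=|M|+\gamma_1n\pm O(\eps n)
\]
in $G_1$. Since only $O(Kr)$ edges were deleted at each vertex, each $G_1[X_i',Y_i']$ is $(O(\eps),\nu/2)$-mixing. Form $R'$ by keeping each edge of $G_1$ independently with probability $\gamma_1$, and put $\nu':=\nu\gamma_1^t/4$. We may assume the following.
\begin{itemize}
\item Each $R'[X_i',Y_i']$ is $(O(\eps),\nu')$-mixing.
\item If $p$ belongs to part $i$, each vertex of $X_i'$ has at least $\gamma_1d/(3K)$ outneighbours in $T_p$ in $R'$.
\item All in- and outdegrees of $G_1\setminus R'$ on $U$ are $d_1\pm O(\eps n)$, where $d_1:=(1-\gamma_1)(|M|+\gamma_1n)\ge|M|+\gamma_1n/2$.
\end{itemize}
By Theorem~\ref{alon}, we can partition $G_1\setminus R'$ into $d_1+O(\eps n)$ linear forests. Each ordinary vertex is a free tail or a free head of only $O(\eps n)$ of them. So all but $O(\sqrt\eps n)$ of the forests have at least $|U|-\sqrt\eps n$ edges. We retain only these, and there are at least $|M|+\gamma_1n/3$ of them.

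For each $c\in M$ in turn, pick uniformly at random a retained forest $F$ which has not been picked before. Delete from $F$ all edges meeting $V(L_c)$, and then delete each other edge independently with probability $\beta$. Let $L_c^*$ be the union of $L_c$ with what is left. We shall extend $L_c^*$ to a Hamilton cycle $C_c$ using edges of $R'$ which have not been used before.

We first bound the number of edges of $R'$ used at a vertex. Let $v\in U\setminus V(L_c)$. There are at least $\gamma_1n/3$ candidates for $F$. In only $O(\eps n)$ of them is $v$ a free tail, or followed by a vertex of $L_c$. So, given all earlier choices, $v$ is a free tail of $L_c^*$ with probability at most $2\beta$. The same holds for free heads. By Azuma's inequality, with probability $1-o(1)$ no vertex is a free tail, or a free head, of more than $3\beta n$ of the $L_c^*$.

So it suffices to show that step $c$ succeeds with probability $1-o(1/n)$, conditional on $F$ and on any history in which at most $3\beta n$ outedges and $3\beta n$ inedges of $R'$ have been used at each vertex. Let $R''$ be the unused part of $R'$. By Proposition~\ref{stable}, each $R''[X_i',Y_i']$ is $(O(\beta),\nu'/2)$-mixing. Let $X_i^*\subseteq X_i'$ and $Y_i^*\subseteq Y_i'$ be the sets of free tails and free heads of $L_c^*$. They have the same size by ($*$).

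With $O(\sqrt\eps n)$ exceptions, a vertex of $X_i'$ lies in $X_i^*$ precisely when its outedge in $F$ is deleted at random, and similarly for $Y_i^*$. So the expected sizes of these sets, and the expected degrees into them in $R''$, are $\beta$ times the original ones up to an error $O(\sqrt\eps n)$. A walk of length $t$ in $R''[X_i',Y_i']$ whose internal vertices avoid $V(L_c)$ has all its internal vertices in $X_i^*$ and $Y_i^*$ with probability at least $\beta^{t-1}$. A vertex of $(X_i'\cap Y_j')\setminus V(L_c)$ lies in $X_i^*\cap Y_j^*$ with probability at least $\beta^2$.

By concentration, with probability $1-o(1/n)$ each $R''[X_i^*,Y_i^*]$ is $(O(\beta),\nu'/8)$-mixing, and $X_i^*\cap Y_j^*\ne\emptyset$ whenever $|X_i'\cap Y_j'|\ge\alpha n/4$. Since $\beta\ll\nu'$, Lemma~\ref{complete} and (P4) then give $C_c$. We fix a successful outcome of the whole process.

\subsection{Covering all edges outside $R$}
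Let $H$ consist of the edges of $G_1$ which lie in no $C_c$ with $c\in M$. Its in- and outdegrees are at most $2\gamma_1n$. Moreover, $H$ contains all of $R'$ except for at most $3\beta n$ outedges at each vertex. So whenever $p$ and $p'$ belong to the same part, $H$ has at least $\gamma_1^2n^2$ edges from $S_p$ to $T_{p'}$. We shall absorb $H$ into the forests $L_c$ with $c\in J$.

Call a set of edges \emph{level} if, for every piece $p$, it has as many edges with tail in $S_p$ as with head in $T_p$. We first make each $L_c$ with $c\in J$ level. If $L_c$ has a surplus of heads at $p$, then by~\eqref{bal} it has a surplus of tails at some $p'$ in the same part. In this case move an edge of $H$ from $S_p$ to $T_{p'}$ which avoids $V(L_c)$ into $L_c$. Similarly, a surplus of tails implies a surplus of heads in the same part. This takes $O(\eps n)$ steps per colour and $O(\eps n^2)$ steps in all, so such an edge is always available.

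Let $H'$ be the rest of $H$. The graph $G$ is level. So are $R$, the cycles $C_c$, the forests $P_c$ and the forests $L_c$ with $c\in J$, and these partition $G\setminus H'$. Hence $H'$ is level. View an edge of $H'$ from $S_p$ to $T_{p'}$ as an arc $pp'$, and partition these arcs into cycles, loops included. This partitions $H'$ into level sets of at most $K$ edges, which we call \emph{blocks}.

Choose this partition to minimize the number of pairs of edges which lie in the same block and share a vertex. Suppose that an edge $e$ of a block $A$, going from $S_p$ to $T_{p'}$, is in such a pair. There are at least $\gamma_1^2n^2/2$ edges of $H'$ from $S_p$ to $T_{p'}$. At most $2Kn$ of them meet $V(A)$, and at most $2n$ lie in a block containing an end of $e$. Exchanging $e$ with any other one of them reduces the number of pairs. So every block consists of vertex-disjoint edges.

Now add the blocks greedily to the forests $L_c$ with $c\in J$. We add a block only to a forest which is vertex-disjoint from it and has fewer than $\sqrt{\gamma_1}n$ edges. Each ordinary vertex lies on at most $5\gamma_1n$ of these forests at any time. So at most $10K\gamma_1n+3\sqrt{\gamma_1}n<q$ colours are excluded, and the process succeeds. Each $L_c$ with $c\in J$ is now a level linear forest with at most $2\sqrt{\gamma_1}n$ edges.

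We extend these forests in turn to edge-disjoint Hamilton cycles, using edges of $R$. At each step, partition the free tails and free heads according to the pieces. At most $q$ edges have been used at any vertex of $R_p$. So by~\eqref{Rp} and Proposition~\ref{stable}, the unused edges of $R_p$ form an $(O(K\gamma_2),\nu\gamma_3^t/8)$-mixing graph on the free tails in $S_p$ and the free heads in $T_p$. The connectivity condition of Lemma~\ref{complete} holds by (P6). Thus that lemma gives a Hamilton cycle $C_c\supseteq L_c$ for every $c\in J$.

\subsection{Decomposing the pieces}
Every edge outside $R$ now lies in a Hamilton cycle $C_c$ with $c\in M\cup J$, or in a forest $P_c$ with $c\in I$. Let $R_p^*$ be the unused part of $R_p$. A vertex of $S_p$ has exactly one outedge in each of these $d$ subgraphs, except in the $r$ forests $P_c$ with $c\in I_p$, where it has none. The same holds for inedges at $T_p$. So $R_p^*$ is $r$-regular.

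As above, $R_p^*$ is $(O(K\gamma_2),\nu\gamma_3^t/8)$-mixing, and it contains no edge $\mu_p(y)y$. By Lemma~\ref{contract}, $(R_p^*)_{\mu_p}$ has a Hamilton decomposition. Let $N_c$, for $c\in I_p$, be the corresponding perfect matchings of $R_p^*$. Since $P_c$ joins each $y\in T_p$ to $\mu_p(y)$, the union $N_c\cup P_c$ is a Hamilton cycle of $G$. Doing this for every piece completes a Hamilton decomposition of $G$, and proves Theorem~\ref{main}(i).

For (ii), we may assume that $G$ is locked, with triangle $Z$. By K\"onig's theorem some $1$-factor $F$ contains an edge of $Z$, and hence all of $Z$. Then $G':=G\setminus F$ is $(d-1)$-regular and $\hat{G'}$ is disconnected.

Suppose that $G'$ is also locked, with triangle $Z'$. Every component of $\hat{G'}\setminus Z'$ has at least $2(d-2)>n/2$ vertices, so there are at most three components. They must be the three parts in the definition of a locked graph. But $Z'$ joins these parts, so $\hat{G'}$ is connected, a contradiction. Hence $G'$ is not locked, and by (i), applied with $\alpha/2$, it decomposes into $d-1$ Hamilton cycles. \qed

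\section{Oriented graphs of degree at least $n/3$}\label{last}

\begin{proof}[Proof of Theorem~\ref{third}]
By Theorem~\ref{main} with $\alpha=1/12$, it suffices to show that a locked $d$-regular oriented graph $G$ with $n\le3d$ is one of $D_1,D_2,D_3$. Take $Z$, $X_i$ and $Y_i$ as in the definition. Each $X_i$ contains exactly one vertex $z_i$ of $Z$, and each $Y_i$ contains exactly one vertex $y_i$ of $Z$. The vertex $z_i$ has $d-1$ outneighbours in $Y_i$, so $|X_i|=|Y_i|\ge2$. Any other vertex of $X_i$ has $d$ outneighbours in $Y_i$. Hence $n=3d$, all the sets $X_i,Y_i$ have size $d$, and $G$ contains every edge from $X_i$ to $Y_i$ except $z_iy_i$.

Put $V_i:=X_i\setminus\{z_i\}$ and $V_i^*:=Y_i\setminus\{y_i\}$, and let $a_{ij}:=|V_i\cap V_j^*|$. As $G$ is oriented, $a_{ii}=0$ and $a_{ij}a_{ji}=0$ for all $i,j$. All row and column sums of $(a_{ij})$ equal $d-1$, so $a_{12}=a_{23}=a_{31}$ and $a_{21}=a_{32}=a_{13}$. After relabelling we may therefore assume that $V_i^*=V_{i+1}$ for all $i$.

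The edges of $Z$ are now $z_iy_{i+1}$ for all $i$, or $z_iy_{i-1}$ for all $i$. Since they form a triangle, there is a fixed $a$ with $y_i=z_{i+a}$ for all $i$. The vertex $z_{i+a}$ receives all edges from $V_i$ and sends all edges to $V_{i+a+1}$, so $a\not\equiv-1 \pmod 3$. If $a\equiv0$, then $G$ is $D_2$ or $D_3$. If $a\equiv1$, then $z_iz_{i+1}=z_iy_i$ is not an edge, and $G$ is $D_1$.
\end{proof}

Theorem~\ref{third} is exact, but Theorem~\ref{main} stops $o(n)$ short of the bound in Jackson's conjecture. We used $\alpha>0$ to exclude a fourth part and to make $G$ robustly connected. These properties fail for graphs close to a blown-up $4$-cycle and for graphs close to two disjoint tournaments, respectively. We have not settled those two cases, but we expect the following.

\begin{conj}
For large $n$, every $d$-regular oriented graph on $n\le4d+1$ vertices contains $d-1$ edge-disjoint Hamilton cycles.
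\end{conj}

\end{document}
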